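\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ord}{\operatorname{ord}}

\title[Uniform bounds for Thue equations]{Uniform Bounds for Thue Equations with Almost Every Right-Hand Side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s, Stewart and Tijdeman conjectured that the number of primitive solutions of a Thue equation $|F(x,y)|=m$ is bounded in terms of the degree $n$ alone. We prove this unconditionally for almost all $m$, with a bound of optimal order: apart from $O_n(X^{3/4})$ integers $m\le X$, every form of content $1$ and non-zero discriminant gives $O(n)$ solutions. If the bound may depend on $n$ and $\epsilon$, there are only $O(X^{2/n+\epsilon})$ exceptions. For a fixed form, we replace the bound $O(n^{1+\omega(m)})$ of Bombieri and Schmidt by $O(\exp((\log\omega(m))^5))$ for all but $O(X^\epsilon)$ of the integers $m\le X$ with $\omega(m)\le \log m/(\log\log m)^6$.
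\end{abstract}
\maketitle

\section{Introduction and statements of the results}\label{Intro}

Let $F\in\mathbb{Z}[x,y]$ be a binary form of degree $n\ge3$ and discriminant $D\neq0$. For a positive integer $m$, consider the Thue equation
\begin{equation}\label{Thue}
|F(x,y)|=m.
\end{equation}

\textbf{Definition}. We write $N_F(m)$ for the number of solutions of \eqref{Thue} in coprime integers, with $(x,y)$ and $(-x,-y)$ counted once. We put
$$
N_n(m)=\sup_F N_F(m),
$$
where $F$ runs over \emph{all} forms of degree $n$, content $1$ and non-zero discriminant.

In 1987, Bombieri and Schmidt \cite{BS} proved for irreducible $F$ that $N_F(m)\ll n^{1+\omega(m)}$, where $\omega(m)$ counts the primes dividing $m$. The dependence on $m$ is believed to be far from the truth. Erd\H{o}s, Stewart and Tijdeman \cite{ETS} conjectured a bound depending on $n$ only. For a fixed form, Schmidt \cite[Chapter III]{Sch} conjectured a bound by a power of $\log m$, and Stewart \cite{Ste} an absolute bound for large $m$.

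The dependence on $m$ has been removed in two situations. The first is when $m$ is small compared with the discriminant. For instance, Akhtari \cite{Akh} gives a bound linear in $n$ when $m$ is somewhat smaller than $|D|^{1/(2n-2)}$; see also \cite{Gyo, Ste}. The second is when $m$ has very large prime power factors. Stewart \cite{Ste} showed that $\omega(m)$ may be replaced by $\omega(g)$, at the cost of a constant depending on $\epsilon$, for any divisor $g\ge m^{2/n+\epsilon}$ of $m$ that is prime to $D$. Thunder \cite{Thu} refined this result. To obtain a prescribed constant bound in this way, one needs a prime power factor exceeding a fixed power of $m$, and a positive proportion of integers have none.

We show that the bound known for $m=1$ holds for almost every $m$, simultaneously for all forms.

\begin{thm}\label{linear}
There is an absolute constant $c$ such that, for every $n\ge3$,
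$$
N_n(m)\le cn
$$
for all but $O_n(X^{3/4})$ positive integers $m\le X$.
\end{thm}

The order $n$ is best possible for each $m$. Indeed, for large $T$ the form $my^n+\prod_{i=1}^n(x-iTy)$ has non-zero discriminant and takes the value $m$ at the $n$ points $(iT,1)$. With a larger constant, we can make the exceptional set essentially as thin as the set of values of a single form.

\begin{thm}\label{uniform}
Let $n\ge3$ and $\epsilon>0$. There is a number $K=K(n,\epsilon)$ such that
$$
N_n(m)\le K
$$
for all but $O_{n,\epsilon}(X^{2/n+\epsilon})$ positive integers $m\le X$.
\end{thm}

Theorem \ref{uniform} reaches integers for which the earlier bounds are weakest. If $A>n/(n-2)$, it applies to almost all of the $X^{1-1/A+o(1)}$ squarefree integers $m\le X$ with no prime factor above $(\log X)^A$. For these integers the quantity $n^{\omega(g)}$ is a power of $\exp(\log m/\log\log m)$.

\textbf{Remark}. An exponent below $1/n$ in Theorem \ref{uniform} would give $N_n(m)\le K$ for \emph{every} $m$. To see this, suppose \eqref{Thue} has more than $K$ primitive solutions $(x_i,y_i)$. After a change of variables, $a=F(1,0)\prod y_i\ne0$. For every $d$ prime to $a$, the form $F(x,dy)$ has content $1$ and takes the values $\pm d^nm$ at the primitive points $(dx_i,y_i)$. So one exception produces $\gg X^{1/n}$ exceptions up to $X$.

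Now fix $F$. It is known that almost all integers represented by $F$ have essentially one representation, with an exceptional set bounded by a fixed positive power of $X$ (see \cite{HB,SX}). Our last theorem has an exceptional set smaller than every power of $X$. Outside this set, the exponential dependence on $\omega(m)$ becomes quasi-polynomial.

\begin{thm}\label{fixed}
Let $F\in\mathbb{Z}[x,y]$ be a form of degree $n\ge3$ and non-zero discriminant, and let $\epsilon>0$. There is a number $C=C(n,\epsilon)$ such that
$$
N_F(m)\le C\exp\left((\log\omega(m))^5\right)
$$
for all but $O_{F,\epsilon}(X^\epsilon)$ of the integers $3\le m\le X$ that satisfy
\begin{equation}\label{range}
\omega(m)\le\frac{\log m}{(\log\log m)^6}.
\end{equation}
\end{thm}

Recall that $\omega(m)\ll\log m/\log\log m$ always. The bound in Theorem \ref{fixed} is $O(\exp((\log\log m)^5))$, while at the end of the range \eqref{range} the bound of Bombieri and Schmidt is $\exp((\log m)^{1-o(1)})$.

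We do not prove the above conjectures for all $m$. For $n\ge4$, a bound depending only on $n$ follows from Lang's conjecture, by \cite{CHM}. According to \cite[Section 1]{Chu}, Goel has deduced bounds subexponential in $\omega(m)$ from an effective truncated Vojta inequality. The paper \cite{Chu} also reports a formal proof of a statement of $abc$ type, which it treats as a hypothesis. Our proofs use no statement of this kind.

The idea is to count the integers $m$ that have many representations. In Section \ref{Prel} we fix notation. In Section \ref{Small} we show that all but $O(n)$ solutions are small, and in Section \ref{Large} we deduce Theorem \ref{linear} for large $n$. In Section \ref{Pairs} we select $k$ pairs of solutions and form their cross-ratios with the roots of $F$. All products of these numbers with exponents $0,\pm1$ have height $O(\sqrt k\log X)$. Yet at most primes where the pairs differ, some such product vanishes to order $\gg k$. In Section \ref{Aux} we show that the cross-ratios satisfy many algebraic relations, which are shared by many values of $m$. The gap between $k$ and $\sqrt k$ is exploited in Section \ref{Det}, where we show that a small part of $m$ nearly determines those primes. Section \ref{End} completes the proofs.

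Several ingredients have earlier sources. Section \ref{Small} rests on the counting argument of Bombieri and Schmidt, which is also used in \cite[Section 4]{Akh} and appears in projective form in \cite[Section 3]{Chu}. The polynomial of Section \ref{Aux} is a multilinear version of Roth's \cite{Roth}. Section \ref{Det} is a $p$-adic determinant argument in the tradition of \cite{HB}. Its extremal choice of monomials is in the spirit of Petridis \cite{Pet}. The device of revealing primes in stages was suggested by the work of Guo and Zhang \cite{GZ} on Reed--Solomon codes.

\section{Preliminaries and Notation}\label{Prel}

From now on, every \emph{form} has integer coefficients, content $1$, degree $n\ge3$ and non-zero discriminant. A \emph{solution} is a primitive vector $P=(x,y)$ satisfying \eqref{Thue}, taken up to sign. Distinct solutions have $|\det(P,P')|\ge1$. Two forms are \emph{equivalent} if they differ by a substitution in $GL_2(\mathbb{Z})$; they then have the same $D$ and the same $N_F(m)$.

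\subsection{Absolute values and heights}
For a place $v$ of a number field $\mathbb{K}$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $d_v=[\mathbb{K}_v:\mathbb{Q}_v]/[\mathbb{K}:\mathbb{Q}]$. The numbers $d_v$ above any place of $\mathbb{Q}$ add up to $1$. For $\alpha\in\mathbb{K}^*$ we have $\sum_vd_v\log|\alpha|_v=0$, and the height of $\alpha$ is
$$
h(\alpha)=\sum_vd_v\log\max(1,|\alpha|_v)=\frac12\sum_vd_v\bigl|\log|\alpha|_v\bigr|.
$$
If $v\mid p$ and $|\alpha|_v\ne1$, then
\begin{equation}\label{nonunit}
\bigl|\log|\alpha|_v\bigr|\ge d_v\bigl|\log|\alpha|_v\bigr|\ge\frac{\log p}{[\mathbb{K}:\mathbb{Q}]}.
\end{equation}
For vectors and linear forms, $\|\cdot\|_v$ is the Euclidean norm if $v$ is infinite and the maximum norm if $v$ is finite.

\subsection{Linear factors}
Write $F=L_1\cdots L_n$ over the splitting field $\mathbb{K}$ of $F$, and put
$$
\ell_{i,v}(P)=\frac{|L_i(P)|_v}{\|L_i\|_v},\qquad
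\theta_{ij,v}=\frac{|\det(L_i,L_j)|_v}{\|L_i\|_v\|L_j\|_v},\qquad
\HH_v=\prod_{i=1}^n\|L_i\|_v .
$$
Then $\ell_{i,v}(P)\le\|P\|_v$ and $\theta_{ij,v}\le1$. By Gauss's lemma, $\HH_v=1$ for finite $v$. For infinite $v$, the number $\HH_v=\HH(F)$ is independent of $v$ and is at least the Mahler measure $M(F)\ge1$. For a solution $P$,
\begin{equation}\label{products}
\prod_i\ell_{i,v}(P)=\frac{|m|_v}{\HH_v},\qquad
\prod_{i<j}\theta_{ij,v}=\frac{|D|_v^{1/2}}{\HH_v^{\,n-1}}.
\end{equation}
If $L=ax+by$, then $L(P)P'-L(P')P=\det(P,P')\,(-b,a)$. This identity and its dual give
\begin{align}
|\det(P,P')|_v&\le\|P\|_v\,\ell_{i,v}(P')+\|P'\|_v\,\ell_{i,v}(P),\label{tri1}\\
\|P\|_v\,\theta_{ij,v}&\le\ell_{i,v}(P)+\ell_{j,v}(P).\label{tri2}
\end{align}
For finite $v$ the sums may be replaced by maxima.

\textbf{Definition}. For each prime $p\mid m$ fix a place $v\mid p$. A solution $P$ is \emph{related to $i$ at $p$} if $i$ is the least index minimizing $\ell_{i,v}(P)$. We put
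$$
m^*=\prod_{p\mid m}p^{\max(1,\ \ord_pm-\ord_pD)} .
$$
Thus $m^*$ divides $m$, has the same prime factors, and is at least $m/|D|$.

\begin{lemma}\label{related}
If $P$ and $P'$ are related to the same index at $p$, then $\ord_p\det(P,P')\ge\ord_pm^*$.
\end{lemma}
\begin{proof}
Let $i$ be the index. By \eqref{products}, $\ell_{i,v}(P)<1$. By \eqref{tri2}, $\ell_{j,v}(P)\ge\theta_{ij,v}$ for $j\ne i$, so \eqref{products} also gives $\ell_{i,v}(P)\le|m/D|_v$. The same holds for $P'$. Now apply \eqref{tri1}.
\end{proof}

\begin{lemma}\label{Rankin}
Fix $A\ge1$. Uniformly for positive integers $Z\le X^A$, at most $X^{o(1)}$ integers $m\le X$ have all their prime factors dividing $Z$.
\end{lemma}
\begin{proof}
For each $\epsilon>0$, their number is at most $X^\epsilon\prod_{p\mid Z}(1-p^{-\epsilon})^{-1}\ll_\epsilon(XZ)^\epsilon$.
\end{proof}

\section{Small Solutions}\label{Small}

In this section we work at one infinite place and omit it from the notation. We write $\HH=\HH(F)$ and $Y=m\HH$. We assume that $m\ge m_0$, where $m_0$ is sufficiently large in terms of $n$.

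\begin{lemma}\label{largesol}
At most $25n$ solutions have $\|P\|>Y^6$.
\end{lemma}
\begin{proof}
For irreducible $F$ this is a weak form of a theorem of Gy\H{o}ry \cite{Gyo}. It also follows from \cite[Theorem 1.7]{Akh}, applied to $F(x,y)$ and $F(y,x)$. That theorem allows at most $11n$ primitive solutions of $|F(x,y)|\le m$ with
$$
y>\left(2^{\frac n{n-2}}\,n^{\frac{2n-1}{2n-4}}\,m^{\frac1{n-2}}M(F)\right)^{\frac n{n-1}}.
$$

Let $F$ be reducible, and let $i$ minimize $\ell_i(P)$. By \eqref{tri2} and \eqref{products},
$$
\ell_i(P)\le2^{n-1}m\HH^{n-2}\|P\|^{1-n}.
$$
Now $L_i$ divides a factor $F_1\in\mathbb{Z}[x,y]$ of $F$ of degree at most $n-1$, and $1\le|F_1(P)|\le\HH\,\ell_i(P)\|P\|^{n-2}$. Hence $\|P\|\le2^{n-1}m\HH^{n-1}$. If $P'$ is another solution with the same $i$ and $\|P'\|\ge\|P\|$, then \eqref{tri1} gives
$$
\|P\|^{n-1}\le2^nm\HH^{n-2}\|P'\|\le2^{2n-1}m^2\HH^{2n-3}.
$$
So $\|P\|\le8m\HH^2\le Y^6$, and each $i$ accounts for at most one solution of norm above $Y^6$.
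\end{proof}

Call $F$ \emph{reduced} if $\HH(F)$ is minimal in its equivalence class. Every class contains a reduced form.

\begin{lemma}\label{smallsol}
If $F$ is reduced, then all but at most $50n$ solutions satisfy
\begin{equation}\label{smallbound}
\|P\|\le m^{65/n}\qquad\text{and}\qquad|\log\ell_i(P)|\le66\log m\quad(1\le i\le n).
\end{equation}
\end{lemma}
\begin{proof}
Put
$$
e_i(P)=\max\left(1,\frac1{2\|P\|\ell_i(P)}\right),\qquad E(P)=\prod_ie_i(P).
$$
Discard the solutions with $\|P\|>Y^6$. For each $i$, list the remaining solutions with $e_i(P)>1$ by increasing norm. If $P'$ follows $P$, then \eqref{tri1} gives $1\le\frac12+\|P'\|\ell_i(P)$, that is, $e_i(P)\le\|P'\|/\|P\|$. Discard the last member of each list. The product of $E(P)$ over the solutions that remain is at most $Y^{6n}$, so at most $24n$ of them have $E(P)>Y^{1/4}$. Discard these too. We have removed at most $50n$ solutions. Let $P$ be any other.

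Put $a_i=\ell_i(P)e_i(P)=\max(\ell_i(P),1/(2\|P\|))$, so that $\prod a_i=mE(P)/\HH$. Complete $P$ to a basis $P,P^*$ of $\mathbb{Z}^2$, where $P^*=\gamma P+R$ with $|\gamma|\le\frac12$ and $R$ orthogonal to $P$. Then $\|R\|=1/\|P\|$, and hence $\ell_i(P^*)\le\frac52a_i$. Comparing $F$ with the equivalent form $F(xP+yP^*)$, we obtain
$$
\HH\le\HH\prod_i3a_i\le3^nm(m\HH)^{1/4}.
$$
Therefore $\HH\le m^2$ and $\prod a_i\le m^2/\HH$.

Since $\det(P,P^*)=\pm1$, we have $\theta_{ij}\le5a_ia_j$. Put $T_{ij}=5a_ia_j/\theta_{ij}^2$. Then $T_{ij}\ge1/\theta_{ij}\ge1$ and $T_{ij}\ge a_ia_j$. By \eqref{products},
$$
\prod_{i<j}T_{ij}\le5^{n^2}(m^2\HH)^{n-1}\le5^{n^2}m^{4(n-1)}.
$$
If $\ell_i(P)$ and $\ell_j(P)$ both exceed $\|P\|^{1/2}$, then $T_{ij}\ge\|P\|$. If neither does, then $T_{ij}\ge\frac12\|P\|^{1/2}$ by \eqref{tri2}. At least $n(n-2)/4$ pairs $i<j$ are of one of these two kinds. It follows that
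$$
\|P\|\le4\cdot5^{24}m^{\frac{32(n-1)}{n(n-2)}}\le m^{65/n}.
$$
Finally, $\|P\|\ge\ell_i(P)\ge m\HH^{-1}\|P\|^{1-n}\ge m^{-66}$.
\end{proof}

Changing the infinite place only permutes the numbers $\ell_i(P)$. So \eqref{smallbound} holds at all infinite places at once.

\section{Forms of large degree and the proof of Theorem \ref{linear}}\label{Large}

\begin{prop}\label{birthday}
The number of $m\le X$ with $N_n(m)\ge52n$ is
$$
O_n\left(X^{400\sqrt{(\log n)/n}}\right).
$$
\end{prop}
\begin{proof}
Let $m\ge m_0$ be such an integer. By Lemma \ref{smallsol}, some form has $2n$ solutions of norm at most $X^{65/n}$. At each prime $p\mid m$ they are related to at most $n$ indices. So, by Lemma \ref{related}, they contain at least $n/2$ disjoint pairs whose determinants are divisible by $p$.

Select each of the $2n$ solutions independently with probability $\gamma=\sqrt{2(\log n)/n}$. Let $t$ be the number selected. Let $q$ be the product of the primes $p\mid m$ that divide no determinant of two distinct selected solutions. A given $p$ divides $q$ with probability at most $(1-\gamma^2)^{n/2}\le1/n$. Hence the mean of $\log q+(130t/n)\log X$ is at most $(1/n+260\gamma)\log X$. Some selection therefore satisfies
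$$
qX^{130t/n}\le X^\beta,\qquad\beta=370\sqrt{(\log n)/n}.
$$
For each $t\le2n$ there are at most $(9X^{130/n})^t$ possibilities for the selected vectors and at most $X^{\beta-130t/n}$ for $q$. Every prime factor of $m$ divides the product of $q$ and the determinants, which is a non-zero integer of size $X^{O_n(1)}$. Lemma \ref{Rankin} completes the proof.
\end{proof}

The exponent in Proposition \ref{birthday} is at most $3/4$ for all but finitely many $n$. For the remaining degrees we apply Theorem \ref{uniform} with $\epsilon=1/12$. So Theorem \ref{linear} will follow from Theorem \ref{uniform}.

\section{Pairs of solutions and their cross-ratios}\label{Pairs}

Fix $0<\delta<1/10$. From now on $C_1,C_2,\ldots$ depend only on $n$ and $\delta$, and $X$ is large in terms of $n$ and $\delta$. Let $k\ge2$ be an integer and let $1/k\le\tau\le\delta$.

Given $k$ pairs of solutions $(P_j,P_j')$, put
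$$
u_{j,i}=\frac{L_i(P_j)\,L_{i+1}(P_j')}{L_i(P_j')\,L_{i+1}(P_j)}\qquad(1\le j\le k,\ 1\le i\le n-1).
$$
These numbers do not change when the form and the solutions undergo a common change of variables. For an integer vector $b=(b_{j,i})$, with the convention $b_{j,0}=b_{j,n}=0$, we have
\begin{equation}\label{monomial}
u^b:=\prod_{j,i}u_{j,i}^{b_{j,i}}=\prod_{j=1}^k\prod_{i=1}^n\left(\frac{L_i(P_j)}{L_i(P_j')}\right)^{b_{j,i}-b_{j,i-1}}.
\end{equation}

\textbf{Definition}. A prime $p$ is \emph{active} for the $j$-th pair if $\ell_{i,v}(P_j)\ne\ell_{i,v}(P_j')$ for some $i$, where $v\mid p$.

The choice of $v$ does not matter, since the Galois group permutes the places above $p$ transitively and permutes the $L_i$ up to scalars. The $n$ ratios $\ell_{i,v}(P_j)/\ell_{i,v}(P_j')$ have product $1$. Hence $p$ is active for the $j$-th pair exactly when $|u_{j,i}|_v\ne1$ for some $i$. Active primes divide $m$. By Lemma \ref{related}, a prime factor of $m$ that is not active for the $j$-th pair divides $\det(P_j,P_j')$.

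\textbf{Definition}. A \emph{configuration} for an integer $m\le X$ consists of a form $F=L_1\cdots L_n$ and $k$ pairs $(P_j,P_j')$ of solutions of \eqref{Thue}, with $P_j\ne\pm P_j'$, having the following properties.
\begin{enumerate}
\item[(i)] The $2k$ vectors have $y\ne0$, and $\max|x|\cdot\max|y|\le X^{2/n+\delta}$, the maxima being taken over these vectors.
\item[(ii)] No prime above $X^\tau$ is active for any pair.
\item[(iii)] $h(u^\lambda)\le150n\sqrt k\log X$ for every $\lambda$ with entries in $\{-1,0,1\}$.
\item[(iv)] The primes that are active for the first pair, but for fewer than $\delta k$ pairs in all, have product at most $X^\delta$.
\end{enumerate}
A solution may occur in more than one pair.

\begin{lemma}\label{select}
If $m_0\le m\le X$ and $N_F(m)\ge k^{C_1k}$, then $m$ has a configuration whose form is equivalent to $F$. Its factorization may be taken to be the one induced by any given factorization of $F$.
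\end{lemma}
\begin{proof}
Assume that $F$ is reduced, and keep the solutions satisfying \eqref{smallbound}. We divide them into classes in two ways.

First, at one infinite place, we require each $\log\ell_{i,v}(P)$ to vary by at most $\frac\delta4\log X$ within a class. This needs at most $(528/\delta+1)^n$ classes.

Second, for each $p>X^\tau$ with $p^e\,\|\,m$, we require $(\ell_{i,v}(P))_i$ to be constant within a class, where $v\mid p$. Each entry lies in $[p^{-e},1]$, and the ramification index is at most $n!$. So there are at most $(n!\,e+1)^n\le(2\,n!)^{ne}$ possible vectors. The sum of these exponents $e$ is at most $1/\tau\le k$.

If $C_1$ is large, some class $\mathcal{S}$ has more than $(4k)^{nk}+1$ members. Any pairs taken from $\mathcal{S}$ satisfy (ii).

Fix $P_0\in\mathcal{S}$. The product of $|L_i(P_0)L_j(P_0)/\det(L_i,L_j)|$ over $i<j$ is $m^{n-1}|D|^{-1/2}$, so one of the factors is at most $m^{2/n}$. For these indices and $P,P'\in\mathcal{S}$,
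$$
|\det(P,P')|=\frac{|L_i(P)L_j(P')-L_j(P)L_i(P')|}{|\det(L_i,L_j)|}\le2X^{2/n+\delta/2}.
$$
Let $\Delta$ be the largest of these determinants. The convex hull of $\pm\mathcal{S}$ has area at least $2\Delta$, and any two of its points have determinant at most $\Delta$. By Minkowski's theorem its successive minima satisfy $\mu_1\mu_2\le2/\Delta$. In dimension two the minima are attained by a basis of $\mathbb{Z}^2$. In this basis the points of $\mathcal{S}$ have $|x|\le\mu_2\Delta$ and $|y|\le\mu_1\Delta$, so $\max|x|\cdot\max|y|\le2\Delta\le X^{2/n+\delta}$. Remove from $\mathcal{S}$ the solution with $y=0$, if there is one. Then (i) holds in the new basis. In the rest of the proof, the $\ell_{i,v}$ still refer to the reduced form.

Put $W_v=66\log m$ for infinite $v$ and $W_v=-\log|m|_v$ for finite $v$. Then $|\log\ell_{i,v}(P)|\le W_v$ for $P\in\mathcal{S}$, and $\sum d_vW_v=67\log m$. Give the places with $W_v>0$ the probabilities $d_vW_v/(67\log m)$, and let $\langle\cdot,\cdot\rangle$ be the resulting inner product. The functions $f_i(P):v\mapsto W_v^{-1}\log\ell_{i,v}(P)$ are bounded by $1$.

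We choose the pairs one at a time and write $\phi_{j,i}=f_i(P_j)-f_i(P_j')$. At the $j$-th step, the fewer than $nk$ numbers $\langle f_i(P),\phi_{l,i}\rangle$ with $l<j$ lie in $[-2,2]$. By the box principle there are distinct $P_j,P_j'\in\mathcal{S}$ with
$$
|\langle\phi_{j,i},\phi_{l,i}\rangle|\le1/k\qquad(l<j,\ 1\le i\le n).
$$
If $|c_j|\le2$ for all $j$, then $\sum_jc_j\phi_{j,i}$ has mean square at most $16k+4k$. By \eqref{monomial} and the Cauchy--Schwarz inequality,
$$
h(u^\lambda)\le\tfrac12\cdot67\log m\cdot n\sqrt{20k}\le150n\sqrt k\log X.
$$
This is (iii).

Finally, let $q_j$ be the product of the primes that are active for the $j$-th pair but for fewer than $\delta k$ pairs in all. Then $\prod_jq_j\le m^{\delta k}$. Renumbering the pairs gives (iv).
\end{proof}

\section{An auxiliary polynomial}\label{Aux}

Let $s\ge3$ be an integer, and let $r\ge2$ be an even integer with
\begin{equation}\label{rchoice}
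s\,(r+1)^{2n+2}\le e^{\delta^2r/8}.
\end{equation}
In particular $r>8/\delta$.

\begin{lemma}\label{poly}
Let $g\le X$ be a positive integer. For each $p\mid g$ let $\pi_p$ be a map from $\{1,\ldots,r\}$ to $\{1,\ldots,n\}$. There is a non-zero multilinear form $Q$ on $(\mathbb{Z}^2)^r$ that vanishes at every $r$-tuple of primitive vectors $P_j=(x_j,y_j)$ satisfying
$$
\max|x_j|\cdot\max|y_j|\le gX^{-\delta}
$$
and
$$
\ord_p\det(P_i,P_j)\ge\ord_pg\quad\text{whenever }p\mid g\text{ and }\pi_p(i)=\pi_p(j).
$$
If $\omega(g)\le s$, then for given $X$ one may choose $Q$ to depend only on the set of maps $\{\pi_p\}$, and not on $g$.
\end{lemma}
\begin{proof}
Let $Q$ be an integral combination of the $V=\binom r{r/2}\ge2^r/(r+1)$ multilinear monomials containing exactly $r/2$ of the $x_j$. Put $\mu=\lceil r/2-\delta r/4\rceil$.

Let $A_1,\ldots,A_n,A_1',\ldots,A_n'$ be pairs of indeterminates. For a map $\pi$ and a set $I\subset\{1,\ldots,r\}$, let $Q_{\pi,I}$ be the result of substituting $A'_{\pi(j)}$ for $P_j$ when $j\in I$, and $A_{\pi(j)}$ otherwise. This polynomial is homogeneous of degree at most $r$ in each of the $2n$ pairs. So it has at most $(r+1)^{2n}$ coefficients, and each is a sum of some of the coefficients of $Q$. Call the coefficients of the $Q_{\pi,I}$ with $|I|<\mu$ the \emph{$\pi$-sums} of $Q$. By Hoeffding's inequality and \eqref{rchoice}, their number is at most
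$$
R=(r+1)^{2n}\,2^re^{-\delta^2r/8}\le\frac V{s(r+1)}.
$$

More than $X^V$ forms $Q$ have all their coefficients in $[0,X]$. The residues of their $\pi_p$-sums modulo $p^{e\mu}$, for all $p^e\,\|\,g$, can be chosen in at most $g^{\mu R}\le X^V$ ways. Taking a difference, we find $Q\ne0$, with coefficients at most $X$ in absolute value, whose $\pi_p$-sums are divisible by $p^{e\mu}$ for every $p^e\,\|\,g$. If $\omega(g)\le s$, the sums themselves can be chosen in at most $(2^rX)^{sR}\le X^V$ ways. In that case we can make them all zero, and this construction does not involve $g$.

Now take vectors as in the statement, and let $p^e\,\|\,g$. For each value $a$ of $\pi_p$, let $A_a$ be one of the vectors $P_j$ with $\pi_p(j)=a$, and complete it to a basis $A_a,A_a'$ of $\mathbb{Z}^2$. Whenever $\pi_p(j)=a$ we then have $P_j=w_jA_a+z_jA_a'$ with integers $w_j,z_j$ and $p^e\mid z_j$. By multilinearity,
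$$
Q(P_1,\ldots,P_r)=\sum_IQ_{\pi_p,I}(A,A')\prod_{j\in I}z_j\prod_{j\notin I}w_j\equiv0\pmod{p^{e\mu}}.
$$
So $g^\mu$ divides $Q(P_1,\ldots,P_r)$. On the other hand, once $X^{\delta/8}>2$,
$$
|Q(P_1,\ldots,P_r)|\le2^rX(gX^{-\delta})^{r/2}<g^{r/2}X^{-\delta r/4}\le g^\mu.
$$
Hence $Q(P_1,\ldots,P_r)=0$.
\end{proof}

Suppose that a configuration is given together with a divisor $g$ of $m^*$ such that $g\ge X^{2/n+2\delta}$. For $p\mid g$, let $\pi_p:\{1,\ldots,2k\}\to\{1,\ldots,n\}$ record the indices to which its $2k$ solutions are related at $p$.

\textbf{Definition}. A finite family of configurations with such divisors is \emph{coherent} if one of the following holds.
\begin{enumerate}
\item[(A)] All members have the same $g$ and the same map $\pi_p$ for each $p\mid g$.
\item[(B)] All members have $\omega(g)\le s$ and the same set of maps $\{\pi_p\}$.
\end{enumerate}
Both $m$ and $F$ may vary within a coherent family.

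\begin{lemma}\label{rank}
Suppose $2k\ge r$, and let $J$ be a positive integer. Consider the matrix $(u^b)$ whose rows are indexed by a coherent family, and whose columns are indexed by the integer vectors $b$ with entries in $[-J,J]$. Its rank is at most $(5nJk)^{n+2r}$.
\end{lemma}
\begin{proof}
Let $t_j,t_j'$ be the ratios $x/y$ for $P_j,P_j'$. We may replace $P_j,P_j'$ by $(t_j,1),(t_j',1)$ in \eqref{monomial}. Multiply each row by the non-zero number $\prod_{j,i}\bigl(L_i(t_j,1)L_i(t_j',1)\bigr)^{2J}$. Each column is now given by a polynomial that is homogeneous of degree $4Jk$ in the two coefficients of each $L_i$, and has total degree at most $4nJk$ in the $2k$ ratios.

By (i) and Lemmata \ref{related} and \ref{poly}, any $r$ of the $2k$ ratios satisfy a non-zero polynomial of degree at most $1$ in each variable, which is the same throughout the family. Its leading monomial in the graded lexicographic order divides the product of these $r$ variables. So, on the family, every monomial involving $r$ or more of the ratios is a linear combination of smaller monomials, with constant coefficients. By induction we need only the monomials involving fewer than $r$ ratios. The rank is therefore at most $(4Jk+1)^n(2k)^r(4nJk+1)^r$.
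\end{proof}

\section{The determinant argument}\label{Det}

The next result does not refer to binary forms. Let $\kappa,J,d,d^*,w$ be positive integers. Let $X\ge3$, $H\ge1$, $G>0$ and $0<\tau\le1$ satisfy
\begin{equation}\label{gain}
G\tau>4dJH.
\end{equation}
Put $\eta=1/(6d)$ and $\Lambda=\{-1,0,1\}^\kappa$.

\textbf{Definition}. Let $u\in(\overline{\mathbb{Q}}^{\,*})^\kappa$ and $\lambda\in\Lambda$. A prime $p\le X^\tau$ is a \emph{peak prime} of $u$, with \emph{direction} $\lambda$, if $|u^\lambda|_v\le p^{-G}$ for some place $v\mid p$ of $\mathbb{Q}(u)$.

\begin{prop}\label{engine}
Let $\UU$ be a finite subset of $(\overline{\mathbb{Q}}^{\,*})^\kappa$ with the following properties.
\begin{enumerate}
\item[(a)] Each point generates a field of degree at most $d$, and any $2^J$ or fewer points generate a field of degree at most $d^*$.
\item[(b)] $h(u^\lambda)\le H\log X$ for all $u\in\UU$ and $\lambda\in\Lambda$.
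\item[(c)] The matrix $(u^b)$, with $u\in\UU$ and $b\in\mathbb{Z}^\kappa\cap[-J,J]^\kappa$, has rank less than $(1+\eta)^{J-1}$.
\item[(d)] Each point has at most $w$ peak primes.
\end{enumerate}
Then there is a set of at most $X^{3J\tau}3^{\kappa Jw}$ positive integers $Z$, each with
$$
\log Z\le2\cdot100^{\kappa J}d^*H\log X,
$$
such that for every $u\in\UU$ one of them is divisible by all peak primes of $u$.
\end{prop}

\begin{proof}
We work in a number field containing all coordinates of all points.

\emph{Step 1. A measure of the size of a subset.} For a sequence $\sigma=(\lambda_1,\ldots,\lambda_l)$ in $\Lambda$ of length $|\sigma|=l\le J$, let $\BB(\sigma)$ be the set of sums of its subsequences, including $0$. Put
$$
A_v(u,\sigma)=\max_{b\in\BB(\sigma)}|u^b|_v=\prod_{i=1}^l\max(1,|u^{\lambda_i}|_v).
$$
By (b),
\begin{equation}\label{rowheight}
\sum_vd_v\log A_v(u,\sigma)\le JH\log X.
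\end{equation}
For non-empty $\VV\subset\UU$, let $\rho(\VV,\sigma)$ be the rank of the matrix $(u^b)$ with $u\in\VV$ and $b\in\BB(\sigma)$. Define
$$
\Psi(\VV)=\max_{0\le|\sigma|\le J}\frac{\rho(\VV,\sigma)}{(1+\eta)^{|\sigma|}}.
$$
The empty sequence shows that $\Psi(\VV)\ge1$. By (c), $\Psi(\VV)<(1+\eta)^{J-1}$, and a sequence attaining the maximum has length less than $J$.

\emph{Step 2. The bad primes of a subset.} Let $|\sigma|<J$ and $\lambda\in\Lambda$, and let $\sigma\lambda$ be $\sigma$ followed by $\lambda$. Then $\BB(\sigma\lambda)=\BB(\sigma)\cup(\BB(\sigma)+\lambda)$. Consider the matrix with rows $\VV$ and columns $\BB(\sigma\lambda)$. Choose a basis $\CC$ among the columns $\BB(\sigma)+\lambda$ for their span. Extend it by $\CC'\subset\BB(\sigma)$ to a basis of the whole column space. Translation by $\lambda$ only rescales the rows, so
\begin{equation}\label{sizes}
|\CC'|=\rho(\VV,\sigma\lambda)-\rho(\VV,\sigma).
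\end{equation}
Choose a non-zero maximal minor $\Delta$ on the columns $\CC\cup\CC'$. It has at most $2^J$ rows.

Make these choices for every $\sigma$ and $\lambda$. Call $p$ \emph{bad} for $\VV$ if one of the minors $\Delta$, or a coordinate of a point indexing one of its rows, is a non-unit at some place above $p$. Let $Z(\VV)$ be the product of the bad primes. By \eqref{rowheight}, $h(\Delta)\le2^{J+1}JH\log X$. Each coordinate has height at most $H\log X$, and there are at most $2\cdot3^{\kappa J}$ pairs $(\sigma,\lambda)$. By (a) and \eqref{nonunit},
\begin{equation}\label{Zsize}
\log Z(\VV)\le4\cdot3^{\kappa J}2^J(2J+\kappa)\,d^*H\log X\le100^{\kappa J}d^*H\log X.
\end{equation}
If $p$ is not bad, Cramer's rule gives, for each $b\in\BB(\sigma)$, an identity
\begin{equation}\label{cramer}
u^b=\sum_{c\in\CC'}\gamma_{bc}u^c+\sum_{c\in\CC}\gamma_{bc}u^c\qquad(u\in\VV)
\end{equation}
whose coefficients are integral at every place above $p$.

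\emph{Step 3. Prescribing peak primes decreases $\Psi$.} Let $q\ge X^\tau$ be squarefree and prime to $Z(\VV)$, and choose $\lambda_p\in\Lambda$ for each $p\mid q$. Let $\VV'$ be the set of $u\in\VV$ for which every $p\mid q$ is a peak prime with direction $\lambda_p$. We claim that, if $\VV'$ is not empty,
\begin{equation}\label{drop}
\Psi(\VV')\le\Psi(\VV)/(1+\eta).
\end{equation}

Suppose not. Let $\sigma$ attain the maximum in $\Psi(\VV')$, and put $\rho=\rho(\VV',\sigma)$. For every $\lambda\in\Lambda$,
$$
\rho(\VV,\sigma\lambda)\le(1+\eta)^{|\sigma|+1}\Psi(\VV)\le(1+\eta)^2\rho,
$$
while $\rho(\VV,\sigma)\ge\rho$. So \eqref{sizes} gives $|\CC'|\le3\eta\rho=\rho/(2d)$.

Take a non-zero $\rho\times\rho$ minor $\Delta'$ with rows $\mathcal{R}\subset\VV'$ and columns in $\BB(\sigma)$. Put $A_v=\prod_{u\in\mathcal{R}}A_v(u,\sigma)$. Trivially $|\Delta'|_v\le A_v$ for finite $v$, and $|\Delta'|_v\le\rho!\,A_v$ for infinite $v$.

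Now let $v\mid p$ with $p\mid q$, and take $\lambda=\lambda_p$. Divide the row of each $u\in\mathcal{R}$ by a number of absolute value $A_v(u,\sigma)$. The resulting matrix is integral at $v$. The two sums in \eqref{cramer} express it as $M'+M''$. Here $M'$ is integral at $v$ and has rank at most $\rho/(2d)$. Since $\CC\subset\BB(\sigma)+\lambda$, the entries of $M''$ in the row of $u$ have absolute value at most $|u^\lambda|_v$.

Let $\nu_v$ be the number of $u\in\mathcal{R}$ with $|u^\lambda|_v\le p^{-G}$. Expand the determinant by linearity in these $\nu_v$ rows only. A non-zero term takes at most $\rho/(2d)$ of them from $M'$. Hence
$$
|\Delta'|_v\le A_v\,p^{-G(\nu_v-\rho/(2d))}.
$$
The places above a given place of $\mathbb{Q}(u)$ have total weight at least $1/d$. Since $p$ is a peak prime with direction $\lambda$ for every $u\in\mathcal{R}$, we get $\sum_{v\mid p}d_v\nu_v\ge\rho/d$. The product formula for $\Delta'$, together with \eqref{rowheight}, now gives
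$$
0\le\rho\log\rho+\rho JH\log X-\frac{G\rho}{2d}\log q.
$$
As $\log\rho\le J\le JH\log X$ and $\log q\ge\tau\log X$, this contradicts \eqref{gain}. So \eqref{drop} holds.

\emph{Step 4. Iteration.} Fix $u\in\UU$ and start with $\VV=\UU$. If the peak primes of $u$ not dividing $Z(\VV)$ have product less than $X^\tau$, stop. Otherwise some of them have a product $q$ with $X^\tau\le q\le X^{2\tau}$, because each is at most $X^\tau$. Choose directions $\lambda_p$ for these peak primes of $u$, replace $\VV$ by the set $\VV'$ of Step 3, and repeat. Note that $u\in\VV'$.

By \eqref{drop}, the process stops after fewer than $J$ steps. At each step there are at most $X^{2\tau}3^{\kappa w}$ possibilities for $q$ and the directions. So, as $u$ varies, at most $(X^{2\tau}3^{\kappa w})^J$ final sets $\VV$ occur. The integers $aZ(\VV)$, with $\VV$ final and $1\le a\le X^\tau$, have the required properties by \eqref{Zsize}.
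\end{proof}

\section{The proofs of Theorems \ref{uniform} and \ref{fixed}}\label{End}

\subsection{Set up}
Given $s\ge3$, let $r$ be the least even integer $r\ge2$ satisfying \eqref{rchoice}. Put $d=n!$ and $\eta=1/(6d)$. Fix an integer $C_2>(600nd^2/\delta^2)^2$, and let $J$ be the least integer $J\ge r$ with
\begin{equation}\label{Jchoice}
(5nC_2J^5)^{n+2r}<(1+\eta)^{J-1}.
\end{equation}
We take
$$
k=C_2J^4,\qquad\tau=\delta/J.
$$
Then $1/k\le\tau\le\delta$ and $2k\ge r$. With constants depending on $n$ and $\delta$, we have $r\ll\log s$ and $J\ll r\log r$. Therefore
\begin{equation}\label{sizesk}
k\log k\le C_3(\log s)^{9/2},\qquad kJ\le C_3(\log s)^{11/2}.
\end{equation}

\begin{lemma}\label{main}
Consider a coherent family in which $\omega(m)\le w$ throughout. Suppose that the splitting fields of any $2^J$ or fewer of its forms generate a field of degree at most $d^*$. Then there is a set of at most $X^{4\delta}e^{C_4kJw}$ positive integers $Z$, each with
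$$
\log Z\le d^*e^{C_4kJ}\log X,
$$
such that for every configuration in the family, one of them is divisible by all primes active for its first pair.
\end{lemma}
\begin{proof}
Apply Proposition \ref{engine} to the set of points $u=(u_{j,i})$ of the family, with
$$
\kappa=k(n-1),\qquad H=150n\sqrt k,\qquad G=\delta k/d.
$$
The choice of $C_2$ gives \eqref{gain}. Condition (a) is clear, (b) is property (iii), and (c) follows from Lemma \ref{rank} and \eqref{Jchoice}. Condition (d) holds because peak primes divide $m$.

Let $p$ be active for at least $\delta k$ pairs of a configuration. By (ii), $p\le X^\tau$. Take a place $v\mid p$ of the splitting field, and let $\lambda_{j,i}$ be the sign of $-\log|u_{j,i}|_v$. By \eqref{nonunit}, $|u^\lambda|_v\le p^{-\delta k/d}$. So $p$ is a peak prime. By (iv), the other primes active for the first pair have product at most $X^\delta$. It remains to multiply the integers given by Proposition \ref{engine} by the positive integers up to $X^\delta$.
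\end{proof}

\subsection{The proof of Theorem \ref{uniform}}
We may assume $\epsilon<1/2$. Take $\delta=\epsilon/8$ and $s=3$, so that $k$ and $J$ depend only on $n$ and $\epsilon$. Put $K=k^{C_1k}$. We count the integers $m_0\le m\le X$ with $N_n(m)>K$. By Lemma \ref{Rankin}, at most $X^{2/n+2\delta+o(1)}$ of them have $\prod_{p\mid m}p<X^{2/n+2\delta}$. We set these aside.

For each remaining $m$, choose a configuration by Lemma \ref{select}. Let $q$ be the product of the primes $p\mid m$ that are not active for the first pair. Then $q$ divides $\det(P_1,P_1')\ne0$, so $q\le X^{2/n+2\delta}$ by (i). The other prime factors of $m$ are at most $X^\delta$, by (ii). Multiplying $q$ by them one at a time, we find a squarefree $g$ with
$$
q\mid g,\qquad g\mid m^*,\qquad X^{2/n+2\delta}\le g\le X^{2/n+3\delta}.
$$
Since $\omega(g)\ll\log X/\log\log X$, there are $n^{2k\omega(g)}=X^{o(1)}$ systems of maps $\pi_p$ for each $g$. So the configurations fall into at most $X^{2/n+3\delta+o(1)}$ coherent families of type (A).

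Apply Lemma \ref{main} to one family, with $d^*=(n!)^{2^J}$ and $w\ll\log X/\log\log X$. It gives at most $X^{4\delta+o(1)}$ integers $Z\le X^{C_5}$. For each $m$ in the family and a suitable $Z$, every prime factor of $m$ divides $gZ$. By Lemma \ref{Rankin}, each $Z$ accounts for at most $X^{o(1)}$ values of $m$. In all we have at most
$$
X^{2/n+7\delta+o(1)}\ll_{n,\epsilon}X^{2/n+\epsilon}
$$
integers. This proves Theorem \ref{uniform}, and with it Theorem \ref{linear}.\qed

\subsection{The proof of Theorem \ref{fixed}}
Take $\delta=\epsilon/8$ with $\epsilon<1/2$, and suppose first that $F$ has content $1$. Fix a factorization of $F$ over its splitting field $\mathbb{K}$. Let
$$
3\le s\le\frac{2\log X}{(\log\log X)^6}.
$$
We claim that, uniformly in $s$, at most $X^{4\delta+o(1)}$ integers $X/2<m\le X$ have $\omega(m)\le s$ and $N_F(m)\ge k^{C_1k}$. Here $o(1)$ may depend on $F$ and $\delta$. By \eqref{sizesk},
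\begin{equation}\label{cheap}
kJs=o(\log X),\qquad s\log\log X=o(\log X).
\end{equation}

For each such $m$, choose a configuration by Lemma \ref{select} and take $g=m^*$. For large $X$ we have $g\ge X/(2|D|)\ge X^{2/n+2\delta}$. The configurations fall into at most $n^{2ks}=X^{o(1)}$ coherent families of type (B). Apply Lemma \ref{main} to each, with $w=s$ and $d^*=n!$. We obtain at most $X^{4\delta+o(1)}$ integers $Z$ in all.

Let $S$ be the set of primes active for the first pair. It consists of at most $s$ prime factors of some $Z$. For given $Z$ there are at most $(1+2\log Z)^s$ such sets, and this is $X^{o(1)}$ by \eqref{cheap}.

Given $S$, the numbers $u_{1,1},u_{1,2}\in\mathbb{K}$ are units at all finite places not above $S$. By (iii) their heights are at most $(\log X)^2$ for large $X$. Hence their orders at each of the at most $n!\,s$ prime ideals above $S$ are $O((\log X)^2)$. Two such numbers with the same orders differ by a unit of height at most $2(\log X)^2$, and $\mathbb{K}$ has $(\log X)^{O(1)}$ such units. So there are $(\log X)^{O(s)}=X^{o(1)}$ possibilities for $(u_{1,1},u_{1,2})$.

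These two numbers determine $m$. Return to the original variables of $F$, and put $z_i=L_i(P_1)/L_i(P_1')$. We know $(z_1:z_2:z_3)$, and it is not $(1:1:1)$ because $P_1$ and $P_1'$ are not proportional. There is a fixed relation $c_1L_1+c_2L_2+c_3L_3=0$ with $c_1c_2c_3\ne0$. The two independent equations
$$
\sum_{i=1}^3c_iL_i(P_1')=0,\qquad\sum_{i=1}^3c_iz_iL_i(P_1')=0
$$
determine $(L_1(P_1'):L_2(P_1'):L_3(P_1'))$. This determines the primitive vector $P_1'$ up to sign, and hence $m=|F(P_1')|$. The claim follows.

By \eqref{sizesk}, $k^{C_1k}\le C_6\exp((\log s)^5)$. Take $s=\max(3,\omega(m))$, and sum the claim over $s$ and over dyadic ranges of $m$. This proves the theorem for content $1$. If $F$ has content $a$, then $N_F(m)=N_{F/a}(m/a)$ when $a\mid m$, and $N_F(m)=0$ otherwise. So the same argument applies to $F/a$ and $m/a$; the factor $2$ in the range of $s$ allows for this change.\qed

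\end{document}
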